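\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
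\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title[Rational curves through prescribed points]{Sharp thresholds for rational curves through prescribed points on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study degree $e$ rational curves through $b$ arbitrary points of a smooth complete intersection. For $R$ forms of degree $d$ in at least $(8d+3)R$ variables, we show that these curves form an irreducible family of the expected dimension once $e\geq db-1$. This threshold is sharp, and we find the largest possible dimension below it. In characteristic $0$ a second argument reaches the optimal number of variables. For hypersurfaces it gives the sharp threshold in $2d+3$ variables.
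\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Rational curves through given points}
Let $k$ be an algebraically closed field and let $X\subset\PP^{n-1}$ be a smooth complete intersection, defined by forms $f_1,\dots,f_R$ of degrees $d_1,\dots,d_R\geq 2$. We put
$$
N=\dim X=n-1-R,\qquad \delta=\sum_{i=1}^R(d_i-1),\qquad r=n-\sum_{i=1}^R d_i=N+1-\delta .
$$
Fix distinct points $p_1,\dots,p_b\in\PP^1$ and any points $y_1,\dots,y_b\in X$, which need not be distinct. This paper concerns the space $\M_{e,b}$ of degree $e$ morphisms $\PP^1\to X$ that send each $p_j$ to $y_j$. It is a fibre of the evaluation map $\Mor_e(\PP^1,X)\to X^b$, and its expected dimension is
$$
\mu=re+N(1-b).
$$
We assume throughout that $b\geq0$ and $e\geq\max\{1,b\}$.

The case $b=0$ has a long history. General $X$ were treated by Harris, Roth and Starr \cite{HRS}, Beheshti and Kumar \cite{BK}, and Riedl and Yang \cite{RY}. For arbitrary smooth hypersurfaces of degree $d$, Browning and Vishe \cite{BV} and Browning and Sawin \cite{BS} used the circle method, with $n$ exponential in $d$. Beheshti and Riedl \cite{BR} obtained a range that is linear in $d$ for fixed $e$, and Yu \cite{Yu} has recently proved the de Jong--Debarre conjecture on lines.

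Less is known for $b\geq 1$, where special choices of the $y_j$ have to be confronted. Answering a question of Sawin, Browning, Vishe and Yamagishi \cite[Thm.~1.2]{BVY} proved that $\M_{e,b}$ is irreducible of dimension $\mu$ when all the $d_i$ are equal to $d$, the characteristic is $0$ or exceeds $d$, and
\begin{equation}\label{eq:BVY}
e\geq (d+1+R)b,\qquad
n\geq\begin{cases} d(d-1)2^{d+1}R+R&\text{if $d\geq3$,}\\ 33R&\text{if $d=2$.}\end{cases}
\end{equation}
Burel \cite{Burel} has since allowed jet conditions and curves of any genus on complex hypersurfaces, again with $n$ exponential in $d$ and with $e$ sufficiently large. Our first result improves both inequalities in \eqref{eq:BVY}, and replaces the first by the best possible one.

\begin{theorem}\label{t:1}
Assume that $d_1=\dots=d_R=d$, that the characteristic of $k$ is $0$ or exceeds $d$, and that
$$
n\geq(8d+3)R.
$$
\begin{enumerate}
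\item[(i)] If $e\geq db-1$, then $\M_{e,b}$ is an irreducible locally complete intersection of dimension $\mu$.
\item[(ii)] If $e<db-1$, then $\dim\M_{e,b}\leq\mu+R(db-1-e)$. Equality holds for a suitable choice of $X$ and $y_1,\dots,y_b$.
\end{enumerate}
\end{theorem}

In particular the threshold does not depend on $R$. On taking $b=0$ and dividing by $\mathrm{PGL}_2$, one also obtains \cite[Thm.~1.1]{BVY} for $n\geq(8d+3)R$. We shall see in Section \ref{s:ex} that (i) fails for large $b$ if $N\geq2$ and $n<(2d+1)R$. Thus the hypothesis on $n$ is within a factor $4$ of the truth.

\subsection*{The optimal number of variables}
In characteristic $0$ we can allow unequal degrees and take $n$ as small as possible.

\begin{theorem}\label{t:2}
Assume that $k$ has characteristic $0$ and that $N>2\delta$.
\begin{enumerate}
\item[(i)] We have $\dim\M_{e,b}\leq\mu+\max\{0,(\delta+1)b-1-e\}$.
\item[(ii)] If $e\geq(\delta+1)b-1+\max\{0,2\delta+3-N\}$, then $\M_{e,b}$ is a normal and irreducible locally complete intersection of dimension $\mu$.
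\end{enumerate}
\end{theorem}

For equal degrees the hypothesis $N>2\delta$ reads $n\geq(2d-1)R+2$. It is optimal for every multidegree. Indeed, if $2\leq N\leq2\delta$ and $b\geq2$, then Lemma \ref{l:linear} provides $X$ and $y_1,\dots,y_b$ such that $\dim\M_{e,b}>\mu$ for all $e\geq b$. When $R=1$ we have $\delta+1=d$, and so the sharp threshold is retained.

\begin{corollary}\label{c:hyp}
Let $k$ have characteristic $0$ and let $n\geq2d+1$. As $X\subset\PP^{n-1}$ runs over smooth hypersurfaces of degree $d$ and $y_1,\dots,y_b$ run over $X$, the largest value of $\dim\M_{e,b}$ is
$$
\mu+\max\{0,db-1-e\}.
$$
Moreover, $\M_{e,b}$ is always normal and irreducible if $e\geq db-1+\max\{0,2d+3-n\}$.
\end{corollary}

For example, on any smooth complex cubic with $n\geq9$, the space $\M_{e,2}$ is irreducible of the expected dimension for $e\geq5$, and this can fail for $e=4$. This may be compared with work of M\^anz\u{a}\c{t}eanu \cite[Cor.~1.4]{Man}, which needs $n\geq10$, $e\geq19-\frac{2}{n-9}$ and a condition on the two points, and with \eqref{eq:BVY}, which needs $n\geq97$ and $e\geq10$.

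Two matters are left open. For hypersurfaces we do not decide irreducibility when $(n,e)$ is one of $(2d+1,db-1)$, $(2d+1,db)$ and $(2d+2,db-1)$. For $R\geq2$ we do not determine the least $n$ for which Theorem \ref{t:1}(i) is true.

\subsection*{Methods}
Theorem \ref{t:1} is proved by counting points over finite fields, as in \cite{BV,BVY}. We estimate exponential sums through Katz's bound in terms of a singular locus. This idea is due to Pugin \cite{Pugin}. It was developed by Sawin \cite{Sawin} for Waring's problem, and by Hase-Liu \cite{HL}, who obtained Birch's theorem for hypersurfaces over $\FF_q(t)$ with $n>2d(d-1)$ and $q$ large. Our degenerations with quadratic weights are of the kind used in \cite{HL}. We apply them to the whole set of frequencies at which the sum is large, so that no division into major and minor arcs is needed. The sharp threshold comes from building the local conditions at $p_1,\dots,p_b$ into the range of summation, and relaxing only a few of them for each frequency.

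The proof of Theorem \ref{t:2} is geometric. We bound families of curves that do not cover $X$ by degenerating them to chains of lines, in the spirit of \cite{HRS}. The input on lines is an inequality of Yu \cite{Yu}, which we extend to complete intersections. Irreducibility then follows from Grothendieck's connectedness theorem, applied to a suitable compactification.

\section{Background on spaces of polynomials}

\subsection{An affine model}
Write $\f=(f_1,\dots,f_R)$ and let $P_e$ be the space of polynomials in $k[t]$ of degree at most $e$. We identify $P_e$ with $H^0(\PP^1,\OO(e))$. A {\em base point} of $g\in P_e^n$ is a common zero of its entries in $\PP^1$. We may suppose that $p_j$ is the point $t=c_j$, with $c_j\in k$. Put
$$
m=\prod_{j=1}^b(t-c_j),\qquad E=e-b.
$$
Choose vectors $a_j\in k^n$ representing the $y_j$, and let $g_0\in P_{b-1}^n$ satisfy $g_0(c_j)=a_j$ for all $j$. We shall work with
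$$
\cV_e=\{h\in P_E^n:\f(g_0+mh)=0\},
$$
which is cut out by the coefficients of the polynomials $f_i(g_0+mh)/m$. Each of its components has dimension at least
\begin{equation}\label{eq:nu}
\nu=n(E+1)-\sum_{i=1}^R(d_ie+1-b)=rE+N+1-\delta b=\mu+1-b.
\end{equation}
The definition also makes sense for $e=b-1$, when $\cV_e$ has at most one point.

\begin{lemma}\label{l:affine}
In the following, maxima are taken over all choices of the $a_j$.
\begin{enumerate}
\item[(i)] We have $\dim\M_{e,b}-\mu\leq\max\dim\cV_e-\nu$.
\item[(ii)] The $h\in\cV_e$ for which $g_0+mh$ has a base point form a closed set of dimension at most $1+\max\dim\cV_{e-1}$.
\item[(iii)] Suppose that every $\cV_e$ is irreducible of dimension $\nu$ and differs from the set in (ii). Then $\M_{e,b}$ is an irreducible locally complete intersection of dimension $\mu$. It is normal if every $\cV_e$ is also smooth in codimension $1$.
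\end{enumerate}
\end{lemma}

\begin{proof}
As the $a_j$ are rescaled, the $\cV_e$ form the fibres of a closed subscheme $\cV\subset\Gm^b\times P_E^n$ over $\Gm^b$. The open part of $\cV$ without base points is a $\Gm$-torsor over $\M_{e,b}$, which gives (i). No $p_j$ is a base point, and (ii) follows on dividing by a linear factor. In (iii), each component of $\cV$ has dimension at least $\nu+b$, and so contains a general fibre. Hence $\cV$ is an irreducible complete intersection. It is smooth at the smooth points of the fibres, and the last claim follows from Serre's criterion.
\end{proof}

We shall often degenerate a closed subvariety $Z$ of a vector space by a one-parameter subgroup $\gamma$ of linear maps. The {\em limit} of $Z$ is the fibre over $\lambda=0$ of the closure of $\{(\lambda,\gamma(\lambda)x):\lambda\neq0,\ x\in Z\}$. It is a non-empty cone if $Z$ is a cone or if $\gamma(\lambda)=\lambda$. When $Z$ is irreducible, each component of the limit has dimension $\dim Z$, by the principal ideal theorem.

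\subsection{Two examples}\label{s:ex}
The first example is modelled on the Eckardt points of cubics, whose effect on spaces of curves is familiar from \cite{CS}.

\begin{lemma}\label{l:eckardt}
Let $d_1=\dots=d_R=d$, let the characteristic be $0$ or exceed $d$, and let $n>(d+1)R$. Then there exist $X$ and $y_1,\dots,y_b$ with $\dim\M_{e,b}\geq\mu+R(db-1-e)$.
\end{lemma}

\begin{proof}
Take $f_i=x_n^{d-1}x_i+F_i(x_1,\dots,x_{n-1})$, where the $F_i$ are general. Then $X$ is smooth at $y=(0:\dots:0:1)$. Suppose that $x\in X\setminus\{y\}$ and $\sum\lambda_i\nabla f_i(x)=0$ for some $\lambda\in\PP^{R-1}$. The derivative in $x_n$ gives $x_n^{d-2}\sum\lambda_ix_i=0$, which confines $(x,\lambda)$ to a variety of dimension $n+R-3$. Each such pair imposes $(n-1)+(R-1)$ independent conditions on the $F_i$. Hence $X$ is smooth.

Take every $y_j$ equal to $y$, and consider the morphisms
$$
(0:\dots:0:mz_{R+1}:\dots:mz_{n-1}:g_n),
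$$
where $z\in P_E^{n-R-1}$ is a non-zero solution of the equations $F_i(0,z)=0$ and $g_n\in P_e$ is general. They form a family of dimension at least
\[
(n-R-1)(E+1)-R(dE+1)+e=\mu+R(db-1-e).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:linear}
Let the characteristic be $0$, let $N\geq2$ and put $l=\lceil N/2\rceil$. For any $d_1,\dots,d_R$ there exist $X$ and $y_1,\dots,y_b$ such that
$$
\dim\M_{e,b}\geq\mu+(\delta-l)e+l(b-1).
$$
\end{lemma}

\begin{proof}
Let $X$ be general subject to containing a linear space $\Lambda$ of dimension $N-l$. It is smooth away from $\Lambda$, by Bertini's theorem. Along $\Lambda$ the Jacobian is a general $R\times(R+l)$ matrix of forms. This drops rank in codimension $l+1>\dim\Lambda$, and so $X$ is smooth. Take all the $y_j$ equal to one point of $\Lambda$. The morphisms with image in $\Lambda$ then form a family of dimension $(N-l+1)e+(N-l)(1-b)$, which is the stated quantity.
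\end{proof}

The excess here is positive if $N\leq2\delta$ and $b\geq2$. For equal degrees and $e=db-1$ it is $(d-1)(dR-l)b-\delta$, which is positive for large $b$ if $n<(2d+1)R$. This justifies the remarks in the introduction.

\section{Application of the circle method}

In this section $d_1=\dots=d_R=d$ and the characteristic is $0$ or exceeds $d$. We put $n'=n-R+1$. We write $\f(x_1,\dots,x_d)$ for the symmetric multilinear map attached to $\f$, and use exponents to indicate repeated arguments.

\subsection{An auxiliary estimate}
For a form $G$ of degree $d$ on a vector space, let $\rk G$ be the codimension of the cone $\nabla G=0$. This rank does not increase under linear substitutions or specialisation of the coefficients, and it is additive for forms in disjoint sets of variables. If $\lambda\in k^R$ is non-zero, the cone $\nabla(\lambda.\f)=0$ lies in $\lambda.\f=0$, and $R-1$ further forms cut it down to the origin, since $X$ is smooth. Hence
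\begin{equation}\label{eq:diag}
\rk\bigl(\lambda_1.\f(z_1)+\dots+\lambda_w.\f(z_w)\bigr)\geq n'w
\end{equation}
for any non-zero $\lambda_1,\dots,\lambda_w\in k^R$.

Given an $R$-tuple $\beta$ of linear forms on $P_{dK}$, we define a form on $P_K^n$ by
$$
G_\beta(u)=\sum_{i=1}^R\beta_i(f_i(u)).
$$

\begin{lemma}\label{l:rank}
Let $K,w\geq0$. The $\beta$ with $\rk G_\beta<n'(w+1)$ form a closed cone of dimension at most $2dRw$.
\end{lemma}

\begin{proof}
For $l=di+j$ with $0\leq j<d$, put $\Omega_l=(d-j)i^2+j(i+1)^2$. This is the least value of $i_1^2+\dots+i_d^2$ over integers with sum $l$, and it is attained only when all of them lie in $\{i,i+1\}$. Introduce the coordinates $\alpha_l=\tau^{\Omega_l}\beta(t^l)\in k^R$. Then
$$
G_\beta\Bigl(\sum_{i=0}^K\tau^{i^2}x_it^i\Bigr)=\sum_{i_1,\dots,i_d}\tau^{i_1^2+\dots+i_d^2-\Omega_{i_1+\dots+i_d}}\,\alpha_{i_1+\dots+i_d}.\f(x_{i_1},\dots,x_{i_d}).
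$$
Letting $\tau\to0$, we obtain a limit cone of the same dimension as ours. At each of its points $\alpha$ the form
$$
H_\alpha=\sum_{i=0}^K\sum_{j=0}^{d-1}\binom dj\alpha_{di+j}.\f(x_i^{d-j},x_{i+1}^j)
$$
has rank less than $n'(w+1)$. Here $\alpha_l=0$ for $l>dK$.

Call $i$ {\em active} if $\alpha_{di+j}\neq0$ for some $0\leq j<d$, and let $j_i$ be the least such $j$. If the dimension exceeds $2dRw$, then some $\alpha$ in the limit has at least $2w+1$ active indices. Choose a set $I$ of $w+1$ of them, all of the same parity. With $\omega_i=d^{K-i}$, substitute
$$
x_i=\sigma^{-j_i\omega_i}z_i,\qquad x_{i+1}=\sigma^{(d-j_i)\omega_i}z_i\qquad(i\in I),
$$
and set the other $x_i$ equal to $0$. For $i\in I$, the term $(i,j)$ of $H_\alpha$ acquires the factor $\sigma^{d(j-j_i)\omega_i}$. The terms $(i+1,j)$ acquire an exponent of at least $\omega_i-(d-1)^2\omega_{i+2}>0$. All the remaining terms vanish. At $\sigma=0$ we are left with $\sum_{i\in I}\binom d{j_i}\alpha_{di+j_i}.\f(z_i)$, which contradicts \eqref{eq:diag}.
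\end{proof}

\subsection{Subspaces adapted to the marked points}
We fix a monic polynomial $\Pi$ of degree $E+1$ as follows. If $E+1\leq(d-1)b$ it is any divisor of $m^{d-1}$. Otherwise it is $m^{d-1}$ times a power of $t-c_0$, where $c_0\notin\{c_1,\dots,c_b\}$. For a monic divisor $\pi$ of $\Pi$, put
$$
W_\pi=(\Pi/\pi)P_{\deg\pi-1}\subset P_E,\qquad \pi^*=\gcd(\pi,m^{d-1}).
$$
For $w\geq0$, let $\cA_w$ be the closed cone of $R$-tuples $\beta$ of linear forms on $P_{dE}$ such that
$$
\rk\bigl(G_\beta|_{W_\pi^n}\bigr)<n'(w+1)\quad\text{whenever}\quad\deg\pi^*\leq d(w+1).
$$

\begin{prop}\label{p:rank}
We have $\cA_0=\{0\}$, and $\dim\cA_w\leq3dRw+R$ for all $w$.
\end{prop}

\begin{proof}
The bound is trivial if $w>E$. Otherwise, fix $\pi_1\mid\Pi$ of degree $w+1$ and write
$$
Q=\Pi/\pi_1=\prod_c(t-c)^{v_c}.
$$
The $\beta$ that vanish on $Q^dP_{dw}$ form a linear space $L$ of codimension $R(dw+1)$. Since $P_{dE}/Q^dP_{dw}=k[t]/(Q^d)$, any $\beta\in L$ is a sum of tuples $\beta^{(c)}$ of linear forms on $k[t]/(t-c)^{dv_c}$. For a set $J$ of roots of $Q$, put $\pi_J=\pi_1\prod_{c\in J}(t-c)^{v_c}$. Then $\deg\pi_J^*\leq w+1+(d-1)\#J$.

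We claim that any $\beta\in\cA_w\cap L$ has at most $w$ non-zero components $\beta^{(c)}$. Suppose instead that $\beta^{(c)}\neq0$ for all $c$ in a set $J$ of size $w+1$. For $c\in J$, let $di_c+j_c$, with $0\leq j_c<d$, be the largest integer for which
$$
\lambda_c=\beta^{(c)}\bigl((t-c)^{di_c+j_c}\bigr)\neq0.
$$
As $i_c<v_c$, we have $\deg\pi_J\geq\sum_{c\in J}(i_c+2)$. Hence $W_{\pi_J}$ surjects onto the product $\prod_{c\in J}k[t]/(t-c)^{i_c+2}$. Choose $A_c,B_c\in W_{\pi_J}$ that map to $(t-c)^{i_c}$ and $(t-c)^{i_c+1}$ in the factor indexed by $c$, and to $0$ in the others. With $\omega_c=d!/(d-j_c)$, substitute
$$
u=\sum_{c\in J}(\sigma^{\omega_c}A_c+B_c)z_c,\qquad z_c\in k^n.
$$
The components with $c\notin J$ contribute nothing to $G_\beta(u)$. For $c\in J$ we have
$$
u=(t-c)^{i_c}\bigl(\sigma^{\omega_c}z_c+(t-c)z_c+(t-c)^2u_c\bigr),
$$
where $u_c$ is polynomial in $t$ and $\sigma$. On expanding $\f(u)$, a term can survive $\beta^{(c)}$ only if it contains at least $d-j_c$ factors $\sigma^{\omega_c}z_c$. If it contains exactly this many, the other factors must all be $(t-c)z_c$. Therefore
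$$
G_\beta(u)=\sigma^{d!}\Bigl(\sum_{c\in J}\binom d{j_c}\lambda_c.\f(z_c)+O(\sigma)\Bigr).
$$
By \eqref{eq:diag} this contradicts $\beta\in\cA_w$, and the claim follows.

Now fix $J$ with $\#J\leq w$. On the $\beta\in L$ supported on $J$, restriction to $(\Pi/\pi_J)^dP_{dK}$ is injective, where $K=\deg\pi_J-1$. Lemma \ref{l:rank} therefore gives $\dim(\cA_w\cap L)\leq2dRw$. Since $\cA_w$ is a cone, the required bound follows. Finally, if $\beta\in\cA_0$ then $G_\beta(Qz)=\beta(Q^d).\f(z)$ has rank less than $n'$. Hence $\beta\in L$, and $\beta=0$ by the claim.
\end{proof}

\subsection{The counting problem}
We now suppose that $\f$, the $a_j$ and $c_0,\dots,c_b$ are defined over a finite field, and we let $\FF_q$ run through its finite extensions. Implied constants are independent of $q$. Let $\psi$ be a non-trivial additive character of $\FF_q$. We use the following estimate of Katz \cite{Katz} (see also \cite[Thm.~7]{HL}). If $F\in\FF_q[x_1,\dots,x_K]$ has degree $d$, prime to $q$, and leading form $G$, then
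\begin{equation}\label{eq:katz}
\sum_{x\in\FF_q^K}\psi(F(x))\ll_{d,K}q^{K-\frac12\rk G}.
\end{equation}

\begin{prop}\label{p:count}
Assume that $n\geq(8d+3)R$. Then
$$
\#\cV_e(\FF_q)\leq q^{\nu+R\max\{0,db-1-e\}}\bigl(1+O(q^{-1/2})\bigr),
$$
with equality if $e\geq db-1$.
\end{prop}

\begin{proof}
In this proof polynomials have coefficients in $\FF_q$, and $g=g_0+mh$. For $\rho\mid\Pi^*$, let $V(\rho)$ be the set of $h\in P_E^n$ with $\f(g)\equiv0\bmod{m\rho}$. The Jacobian matrix has rank $R$ at each $a_j$ and $\deg\rho\leq E+1$, so Hensel's lemma gives
\begin{equation}\label{eq:hensel}
\#V(\rho)=q^{n(E+1)-R\deg\rho}.
\end{equation}
Let $\varpi:P_{de}\to P_{dE}$ send a polynomial to its quotient on division by $m^d$. Let $T$ be the number of $h\in V(\Pi^*)$ with $\varpi\f(g)=0$. Then $\#\cV_e(\FF_q)\leq T$, with equality if $e\geq db-1$, since then $\Pi^*=m^{d-1}$. By orthogonality,
$$
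T=q^{-R(dE+1)}\sum_\beta S(\beta),\qquad S(\beta)=\sum_{h\in V(\Pi^*)}\psi\bigl(\beta.\varpi\f(g)\bigr),
$$
where $\beta$ runs over $R$-tuples of linear forms on $P_{dE}$. By \eqref{eq:nu} and \eqref{eq:hensel}, the term $\beta=0$ is the main term in the proposition.

Let $\beta\neq0$ and let $w$ be the least integer with $\beta\in\cA_w$. Then $1\leq w\ll1$. Since $\beta\notin\cA_{w-1}$, there exists $\pi$ with $\deg\pi^*\leq dw$ such that $G_\beta$ has rank at least $n'w$ on $W_\pi^n$. Now $S(\beta)$ is the average of
$$
\sum_{h\in V(\Pi^*/\pi^*)}\psi\bigl(\beta.\varpi\f(g)+\gamma.\f(g)\bigr)
$$
over all $R$-tuples $\gamma$ of linear forms on $\FF_q[t]/(m\Pi^*)$. The set $V(\Pi^*/\pi^*)$ is a union of cosets of $W_\pi^n$. On each coset the phase has leading form $G_\beta|_{W_\pi^n}$, because $\gamma$ kills the multiples of $m^d$. Thus \eqref{eq:katz} and \eqref{eq:hensel} yield
$$
S(\beta)\ll\#V(\Pi^*/\pi^*)\,q^{-n'w/2}\leq S(0)\,q^{dRw-n'w/2}.
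$$
Proposition \ref{p:rank} shows that $\#\cA_w(\FF_q)\ll q^{3dRw+R}$. As $n'\geq8dR+2R+1$, we conclude that
\[
\sum_{\beta\neq0}|S(\beta)|\ll S(0)\sum_{w\geq1}q^{4dRw+R-n'w/2}\ll S(0)\,q^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Deduction of Theorem \ref{t:1}}
Over a finite field, Proposition \ref{p:count} and the Lang--Weil estimate give
\begin{equation}\label{eq:dimV}
\dim\cV_e\leq\nu+R\max\{0,db-1-e\}.
\end{equation}
If $e\geq db-1$ they also show that there is exactly one geometric component of dimension $\nu$. There are none of smaller dimension, and so $\cV_e$ is geometrically irreducible. These conclusions are constructible conditions on the data $(\f,c_j,a_j)$, which range over a scheme of finite type over $\mathbb{Z}[1/d!]$. They hold at every closed point, and hence over $k$.

Note that \eqref{eq:dimV} is trivially true for $e=b-1$. If $e\geq db-1$, it follows that the set in Lemma \ref{l:affine}(ii) has dimension at most $\nu-r+R+1<\nu$. The theorem is now a consequence of Lemmas \ref{l:affine} and \ref{l:eckardt}.\qed

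\section{Thin families of curves}

From now on the degrees $d_i$ are arbitrary and the characteristic is $0$. By the Lefschetz principle we may take $k=\CC$. We assume that
$$
\theta=N-2\delta\geq1,\qquad\text{so that}\qquad r=\theta+\delta+1,\quad 2r=N+2+\theta.
$$
Let $\cC_E=\{h\in P_E^n:\f(h)=0\}$.

\begin{defi}
A subspace $T\subset P_E^n$ is {\em deficient} if its values at each point of $\PP^1$ span a space of dimension at most $N$. An irreducible variety $Z\subset P_E^n$ is {\em $D$-thin} if its general tangent space lies in a deficient subspace of dimension $D$. It is {\em thin} if this holds for some $D$.
\end{defi}

A vector bundle $\cF$ on $\PP^1$ that is generically generated by its sections has no negative summand. Hence it is globally generated, with $H^1(\cF)=0$ and $h^0(\cF(-1))=\deg\cF$. In particular, if $\cE\subset\OO(E)^n$ has rank $N+1$ and $H^1(\cE)\neq0$, then $H^0(\cE)$ is deficient. The goal of this section is the following estimate.

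\begin{prop}\label{p:thin}
Put $\rho=(r-1)E+N$. Let $Z$ be a $D$-thin closed subvariety of $\cC_E$ or of $\cV_e$. Then $\dim Z\leq\rho$. If $D>\rho$, then $\dim Z\leq\rho-\min\{\theta-1,2\}$.
\end{prop}

\subsection{Limits of tangent spaces}
We need a form of Thom's condition $a_f$ (see \cite{Hir}), whose short proof we include.

\begin{lemma}\label{l:thom}
Let $\Gamma\subset\Gm\times\AA^K\times\Gr(D,K)$ be an irreducible locally closed variety, with points $(\lambda,x,T)$. Suppose that $dx$ maps $\ker d\lambda$ into $T$ at a general point of $\Gamma$. Let $Z\subset\AA^K$ be irreducible and let $x\in Z$ be general. Then $T_xZ\subset T$ whenever $(0,x,T)$ lies in the closure $\overline\Gamma$.
\end{lemma}

\begin{proof}
The conclusion is a closed condition over the smooth locus of $Z$. So it suffices to check it at a general point of each component $\Gamma_0$ of $\overline\Gamma\cap\{\lambda=0,\ x\in Z\}$ that dominates $Z$. The normalised blow-up of $\overline\Gamma$ along $\Gamma_0$ contains a prime divisor dominating $\Gamma_0$. Near a general point of this divisor there are analytic coordinates $\epsilon,w_1,w_2,\dots$ in which the divisor is $\epsilon=0$ and $\lambda$ is a power of $\epsilon$. The vectors $\partial x/\partial w_i$ lie in $T$ generically, and hence also when $\epsilon=0$. There they span $T_xZ$, by generic smoothness.
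\end{proof}

Suppose that $Z$ is $D$-thin and that $Z_0$ is a component of its limit under $\gamma$. Choose an irreducible variety of pairs $(h,T)$ dominating $Z$, where $T\supset T_hZ$ is deficient of dimension $D$. On applying the lemma to the triples $(\lambda,\gamma(\lambda)h,\gamma(\lambda)T)$, we see that the general tangent space of $Z_0$ lies in a limit of spaces $\gamma(\lambda)T$. The same reasoning applies with any other closed condition on $T$ in place of deficiency.

\subsection{Families of lines}
For hypersurfaces the next result is contained in Yu's proof of \cite[Thm.~1.4]{Yu}. We follow his treatment of the determinant on the cone of lines through a point, but finish with a vanishing theorem instead of Schubert calculus.

\begin{lemma}\label{l:lines}
Suppose that an irreducible family of lines on $X$, of dimension at least $N-1$, sweeps out a variety $Y$ of codimension $c\geq1$ in $X$. On a general line of the family, let $\cG\subset\OO(1)^n$ be the subbundle whose general fibre is given by the tangent space of the affine cone over $Y$. Then $\deg\cG\leq r-c$.
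\end{lemma}

\begin{proof}
Let $y\in Y$ be general, and let $S$ be a smooth projective model of a component of the family of lines through $y$. Then $\dim S\geq c$, and a general member of $S$ is general in the original family. Let $U\to S$ be the universal line and let $H$ be the pull-back of $\OO_X(1)$ to $U$. This is nef and big, and it is trivial on the section $S_0\subset U$ that is contracted to $y$.

The gradients of the $f_i$ embed $\cA=\bigoplus_iH^{1-d_i}$ as a subbundle of $\OO_U^n$, with quotient $\cQ$, say. Over the smooth locus of $Y$, the linear forms vanishing on its affine tangent spaces define a subbundle of $\cQ$ of rank $c$. Extend it to a saturated subsheaf $\cW\subset\cQ$. This is a subbundle outside codimension $2$, and so along a general fibre of $U\to S$. On that fibre $\cQ/\cW$ is dual to $\cG(-1)$, whence $\cW$ has degree
$$
a=\delta+\deg\cG-(N+1-c)=\deg\cG-(r-c).
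$$
Since $y$ is a smooth point of $Y$, the line bundle $\det\cW$ is trivial on $S_0$. As $\Pic U=\Pic S\oplus\mathbb{Z}H$, it follows that $\det\cW=H^a$. Thus $\bigwedge^c\cQ\otimes H^{-a}$ has a non-zero section.

On the other hand, $\bigwedge^c\cQ$ has a Koszul resolution whose term in homological degree $j$ is $\mathrm{Sym}^j\cA\otimes\bigwedge^{c-j}\OO_U^n$, for $0\leq j\leq c$. If $a>0$, each term becomes a sum of negative powers of $H$ after twisting by $H^{-a}$. These have no cohomology in degrees below $\dim U$, by the Kawamata--Viehweg theorem \cite[Thm.~4.3.1]{Laz}. Since $c<\dim U$, this forces $H^0(\bigwedge^c\cQ\otimes H^{-a})=0$. Hence $a\leq0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:thin}}
A component of the limit of $Z$ under $\gamma(\lambda)=\lambda$ is a $D$-thin cone in $\cC_E$. We may therefore assume that $Z$ is such a cone. If $E=0$ then $\dim Z\leq D\leq N$, and so we may assume that $E\geq1$.

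We first degenerate to chains of lines. Write $h=\sum_j\lambda^{j^2}x_jt^j$ and take the limit in the coordinates $x_0,\dots,x_E$. For $1\leq i\leq E$ we have
$$
\lambda^{i(i-1)}h(\lambda^{1-2i}t)=\sum_j\lambda^{(j-i)(j-i+1)}x_jt^j,
$$
which becomes $t^{i-1}(x_{i-1}+tx_i)$ at $\lambda=0$. On replacing $Z$ by a component of the limit, we obtain the following properties.
\begin{enumerate}
\item[(a)] At every point of $Z$ we have $x_{i-1}+tx_i\in\cC_1$ for each $i$.
\item[(b)] The general tangent space of $Z$ lies in a space $T$ of dimension $D$ whose image $T_i\subset P_1^n$ under $x_{i-1}+tx_i$ is deficient for each $i$.
\end{enumerate}
These conditions are closed and are preserved by scaling the $x_i$ separately. After $E+1$ further limits, we may assume that $Z$ is invariant under all such scalings.

Let $u_i\leq N$ be the dimension of the image of $Z$ under $x_i$, and let $L_i$ be the closure of its image under $(x_{i-1},x_i)$. Filtering a general tangent space by the first non-zero coordinate gives $\dim Z\leq u_0+\sum_i(\dim L_i-u_{i-1})$. We rewrite this as
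$$
\rho-\dim Z\geq\Delta=N-\frac{u_0+u_E}2+\sum_{i=1}^E\epsilon_i,\qquad
\epsilon_i=r-1-\dim L_i+\frac{u_{i-1}+u_i}2.
$$
Note that $\Delta$ is an integer.

Call $i$ {\em large} if a general point of $L_i$ spans a line and these lines form a family of dimension at least $N-1$. Let $c_i$ be the codimension of the variety $Y$ that they sweep out. By the invariance of $Z$, for any fixed $t\neq0$ the map $x_{i-1}+tx_i$ dominates the cone over $Y$. Hence the general tangent space of $L_i$ lies in $H^0(\cG)$ and generically generates $\cG$, in the notation of Lemma \ref{l:lines}. By (b) we have $c_i\geq1$. The sections of $\cG$ vanishing at a given point form a space of dimension $\deg\cG\leq r-c_i$. Thus
\begin{equation}\label{eq:large}
\dim L_i\leq\min\{u_{i-1},u_i\}+r-c_i\leq N+r+1-2c_i,
\end{equation}
and so $\epsilon_i\geq c_i-1+\frac12|u_i-u_{i-1}|$.

Otherwise call $i$ {\em small}. If the general pair in $L_i$ is linearly dependent then $\dim L_i\leq N+1$. If not, then $\dim L_i\leq N+2$. Equality forces $L_i$ to contain every basis of a general line of the family, so that $u_{i-1}=u_i$. Since also $\dim L_i\leq u_{i-1}+u_i$, we obtain
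\begin{equation}\label{eq:small}
\epsilon_i\geq r-1-\frac{N+2}2=\frac\theta2-1,
\end{equation}
with equality only if $u_{i-1}=u_i=(N+2)/2$. Now $2\epsilon_i$ is an integer and $N\equiv\theta\bmod2$, whence $\epsilon_i\geq\lfloor(\theta-1)/2\rfloor$. It follows that $\Delta\geq0$, which is the first assertion.

Suppose now that $D>\rho$. Call $i$ {\em good} if it is large and $c_i=1$. In this case $\cG$ has rank $N$, and the deficient space $T_i$ must lie in $H^0(\cG)$. If every $i$ were good, then filtering $T$ as above would give $D\leq N+(r-1)E$. Hence some index is not good. There is nothing more to prove if $\theta=1$.

Let $\theta=2$ and suppose that $\Delta=0$. Then $u_0=N$ and all the $\epsilon_i$ vanish. The first index $i$ that is not good is therefore small, with $u_{i-1}=N$ and with equality in \eqref{eq:small}. This gives $N=2$, whereas $N=\theta+2\delta\geq4$. Hence $\Delta\geq1$.

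Finally let $\theta\geq3$. Any index that is not good has $\epsilon_i\geq1$, and so we may assume that there is just one such index $i$. The triangle inequality gives
$$
\Delta\geq N-\frac{u_{i-1}+u_i}2+\epsilon_i=N+r-1-\dim L_i.
$$
If $i$ is large this is at least $2$, by \eqref{eq:large}. If $i$ is small it is at least $r-3\geq2$.\qed

\section{Geometric deductions}

We now prove Theorem \ref{t:2}. Put
$$
s=\nu-\rho=e+1-(\delta+1)b.
$$
The hypothesis in part (ii) says that
\begin{equation}\label{eq:hyp}
s\geq0\quad\text{and}\quad s+\theta\geq3.
\end{equation}
Under \eqref{eq:hyp}, Proposition \ref{p:thin} gives $\dim Z\leq\nu-2$ whenever $D>\rho$.

\subsection{The dimension and the singular locus}
For non-zero $g\in\cC_e$, let $\cK_g$ be the kernel of the Jacobian map $\OO(e)^n\to\bigoplus_i\OO(d_ie)$. Let $o_p$ be the order of vanishing of $g$ at $p\in\PP^1$. Since $X$ is smooth, $\cK_g$ has rank $N+1$ and the cokernel has length $\delta o_p$ at $p$. Hence
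\begin{equation}\label{eq:chi}
\chi(\cK_g)=re+N+1+\delta\sum_po_p.
\end{equation}
Suppose that $g$ is a general point of a subvariety of $\cC_e$ and that $p$ is a base point of $g$. Locally on the subvariety we may write $g=(t-p)^{o_p}g'$, with $p$ and $g'$ holomorphic, after a change of coordinate if $p=\infty$. On differentiating, we find that the germ at $p$ of any tangent vector lies in
\begin{equation}\label{eq:base}
(t-p)^{o_p}\cK_g+\CC\,(t-p)^{o_p-1}g'.
\end{equation}
This submodule of $\cK_g$ has colength $(N+1)o_p-1\geq\delta o_p+r-1$.

\begin{lemma}\label{l:interior}
We have $\dim\cV_e\leq\max\{\nu,\rho\}$. If \eqref{eq:hyp} holds, then outside a closed set of dimension at most $\nu-2$ the scheme $\cV_e$ is smooth of dimension $\nu$ and $g_0+mh$ has no base points.
\end{lemma}

\begin{proof}
Put $g=g_0+mh$. The Zariski tangent space of $\cV_e$ at $h$ is $H^0(\cK_g(-b))$, and $\chi(\cK_g(-b))=\nu+\delta\sum o_p$. Let $Z$ be a reduced component of $\cV_e$. If $Z$ is thin then $\dim Z\leq\rho$. Otherwise its general tangent space generates a subsheaf $\cF\subset\cK_g(-b)$ of full rank, and \eqref{eq:base} gives $\dim Z\leq h^0(\cF)=\chi(\cF)\leq\nu$. This proves the first claim, which is trivially true for $e=b-1$ as well.

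Assume \eqref{eq:hyp}, so that $r\geq3$ and $r+s\geq5$. By Lemma \ref{l:affine}(ii), the locus with base points has dimension at most
$$
1+\max\{\nu-r,\nu-s-r+1\}\leq\nu-2.
$$
Away from it, a tangent space of dimension greater than $\nu$ forces $H^1(\cK_g(-b))\neq0$, and so is deficient. Each component of the locus where this happens is therefore $D$-thin for some $D>\nu\geq\rho$, and has dimension at most $\nu-2$.
\end{proof}

Theorem \ref{t:2}(i) follows from this and Lemma \ref{l:affine}. We henceforth assume \eqref{eq:hyp}.

\subsection{A compactification}
Homogenising the equations of $\cV_e$ would introduce all of $\cC_E$ at infinity, which is too large. We avoid this by imposing the equations to high order at the $c_j$ before taking a closure. Put $\ell_i=d_i+\delta$. Then $\ell_ib\leq d_ie+1$, since for $b\geq1$ we have
$$
d_ie+1-\ell_ib\geq(d_i-1)(\delta b-1)\geq0.
$$
Fix a large integer $K$. For $(\lambda,h)\in\AA^1\times P_K^n$ we now write $g=\lambda g_0+mh$, and we put
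$$
\Sigma^\circ=\{(\lambda,h):\lambda\neq0,\ m^{\ell_i}\mid f_i(g)\text{ for }1\leq i\leq R\}.
$$
By Hensel's lemma this is an iterated affine bundle over $\Gm$, with fibres of dimension $n(K+1)-\sum(\ell_i-1)b$. Its closure $\Sigma$ is an irreducible cone.

Let $\Phi$ be the following system of forms in $(\lambda,h)$: the coefficients of $t^l$ in $h$ for $E<l\leq K$, and the coefficients of $t^l$ in $f_i(g)$ for $\ell_ib\leq l\leq d_ie$. It consists of $\dim\Sigma-\nu-1$ forms. At a zero of $\Phi$ on $\Sigma$, the polynomial $f_i(g)$ is a multiple of $m^{\ell_i}$ of degree less than $\ell_ib$, and so vanishes. Thus the zero locus of $\Phi$ in $\Sigma^\circ$ is $\Gm\times\cV_e$. Its zero locus in $\Sigma\cap\{\lambda=0\}$ is a cone $\cV_\infty\subset\cC_E$, all of whose components have dimension at least $\nu$.

The tangent space to the fibre of $\Sigma^\circ\to\Gm$ at $(\lambda,h)$ is
$$
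\{u\in P_K^n:m^{\ell_i-1}\mid\nabla f_i(g).u\text{ for }1\leq i\leq R\}.
$$
It is the preimage of a submodule of $(\CC[t]/(m^\ell))^n$, where $\ell=\max\ell_i$, of colength $\sum(\ell_i-1)$ at each $c_j$. The same is therefore true of any limit $\tau$ of these spaces at a point $(0,h)$, with $0\neq h\in\cV_\infty$. Let $\cT\subset\OO(E)^n$ be the subsheaf defined by the limiting submodule, and put $\cE=\cT\cap\cK_h$. Passing to the limit in the divisibility conditions, we have
\begin{equation}\label{eq:div}
m^{\delta}\mid\nabla f_i(h).u\qquad(u\in\tau).
\end{equation}
Comparing degrees as before, we deduce that
\begin{equation}\label{eq:tau}
\tau\cap\ker d\Phi=H^0(\cE).
\end{equation}

\begin{lemma}\label{l:local}
If $h(c_j)\notin\CC a_j$, then $\cK_h/\cE$ has length $\delta$ at $c_j$.
\end{lemma}

\begin{proof}
For $l\leq d_i$, the coefficient of $(t-c_j)^l$ in $f_i(g)$ vanishes on $\Sigma^\circ$. As a polynomial in $(\lambda,h)$ it has the shape
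$$
\lambda^{d_i-l}\Bigl(\binom{d_i}lm'(c_j)^lf_i\bigl(a_j^{d_i-l},h(c_j)^l\bigr)+O(\lambda)\Bigr).
$$
The second factor therefore vanishes on $\Sigma$. Hence the line spanned by $a_j$ and $z=h(c_j)$ lies in $X$. On this line the Jacobian map $\OO^n\to\bigoplus\OO(d_i-1)$ is surjective. Its kernel has degree $-\delta$ and no positive summand, and so the map is surjective on global sections after twisting by $\OO(\delta)$.

Consider the local ring of $\AA^1\times P_K^n\times\AA^1_t$ at $(0,h,c_j)$, with maximal ideal $\mathfrak m$, and let $I=(\lambda,m)$. We have $g\equiv\lambda a_j+mz\bmod{\mathfrak mI}$. By the previous paragraph and Nakayama's lemma, the Jacobian matrix at $g$ maps $(I^\delta)^n$ onto $\bigoplus_iI^{\ell_i-1}$. Thus there are vectors $v_1,\dots,v_R$ over this ring with
$$
\nabla f_i(g).v_i=m^{\ell_i-1},\qquad\nabla f_{i'}(g).v_i=0\quad(i'\neq i).
$$
At nearby points of $\Sigma^\circ$, the germs of the $v_i$ at $t=c_j$ satisfy the local conditions that define the tangent space. Their limits therefore lie in the stalk of $\cT$. Together with \eqref{eq:div}, this shows that at $c_j$ the Jacobian matrix of $h$ maps $\cT$ onto $m^\delta\OO^R$. It maps $\OO^n$ onto $\OO^R$. The required length is thus $\sum(\ell_i-1)-R\delta=\delta$.
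\end{proof}

\begin{lemma}\label{l:infinity}
Let $Z$ be a component of $\cV_\infty$ and let $h\in Z$ be general. Then $\dim Z=\nu$, and $\tau\cap\ker d\Phi=T_hZ$ for every limit $\tau$ at $(0,h)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:thom} and \eqref{eq:tau}, the sheaf $\cF$ generated by $T_hZ$ lies in $\cE$. Call $p\in\PP^1$ {\em exceptional} if it is a base point of $h$, or if $p=c_j$ and $h(c_j)\in\CC^*a_j$. We claim that there are no exceptional points.

Suppose first that $\cF$ has rank $N+1$. Then \eqref{eq:chi} gives
$$
\nu\leq\dim Z\leq\chi(\cF)=\nu+\delta b+\delta\sum_po_p-\operatorname{length}(\cK_h/\cF).
$$
At a point $c_j$ that is not exceptional the length is at least $\delta$, by Lemma \ref{l:local}. At a base point it is at least $\delta o_p+r-1>\delta o_p+\delta$, by \eqref{eq:base}. At any other exceptional point it is at least $N>\delta$. An exceptional point would therefore give a contradiction.

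Suppose next that $\cF$ has rank at most $N$, and let $\cF'$ be its saturation in $\OO(E)^n$. Then $H^0(\cF')$ is deficient. Since $\dim Z\geq\nu$, Proposition \ref{p:thin} forces $h^0(\cF')\leq\rho\leq\dim Z$. Hence $T_hZ=H^0(\cF')$. The subbundle $\cF'$ is globally generated, and it has rank at least $2$ because $\rho>E+1$. Thus the values of $T_hZ$ at any point span a space of dimension at least $2$. At an exceptional point they would lie on a line through the origin, and so the claim follows.

Lemma \ref{l:local} now gives $\chi(\cE)=\nu$ for every $\tau$. If a dense set of $h\in Z$ admitted a limit with $H^1(\cE)\neq0$, then $Z$ would be $D$-thin for some $D>\nu$. This would give $\dim Z\leq\nu-2$. Hence $h^0(\cE)=\nu\leq\dim Z$, and the lemma follows from \eqref{eq:tau}.
\end{proof}

\subsection{Completion of the proof}
Let $\widetilde\Sigma$ be the normalisation of $\Sigma$, and let $\widetilde\cV\subset\widetilde\Sigma$ be the zero locus of $\Phi$. We first show that $\widetilde\cV$ is smooth at each point $\xi$ above $(0,h)$, where $h$ is as in Lemma \ref{l:infinity}.

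Choose a system $L$ of $\nu$ linear forms that restrict to coordinates on $T_hZ$, and consider
$$
\Psi=(\lambda,\Phi,L):\widetilde\Sigma\to\AA^{\dim\Sigma}.
$$
The point $\xi$ is isolated in its fibre. Moreover, $\Psi$ is \'etale at the nearby points with $\lambda\neq0$. Otherwise some limit $\tau$ would contain a non-zero vector killed by both $d\Phi$ and $L$, contrary to Lemma \ref{l:infinity}. Hence a connected normal analytic neighbourhood of $\xi$ is a finite cover of a polydisc, unramified outside $\lambda=0$. Such a cover is obtained by extracting a root $\epsilon$ of $\lambda$. Thus $(\epsilon,\Phi,L)$ is a system of local coordinates at $\xi$, and $\widetilde\cV$ is smooth there.

Every component of $\widetilde\cV$ has dimension at least $\nu+1$, and so none lies in $\lambda=0$. In view of Lemma \ref{l:interior}, the projectivisation of $\widetilde\cV$ has pure dimension $\nu$ and is smooth outside a closed set of dimension at most $\nu-2$.

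We now invoke Grothendieck's connectedness theorem \cite[Exp.~XIII, \S2]{SGA2}. Let $W$ be an irreducible projective variety, and take $l<\dim W$ sections of positive powers of an ample line bundle. The theorem states that their common zero locus remains connected after removing any closed set of dimension less than $\dim W-l-1$. We apply it to the projectivisation of $\widetilde\Sigma$ and the forms $\Phi$, for which $\dim W-l=\nu$. It follows that $\widetilde\cV$ is irreducible. Hence $\cV_e$ is non-empty and irreducible, of dimension $\nu$.

Theorem \ref{t:2}(ii) now follows from Lemmas \ref{l:affine} and \ref{l:interior}. Corollary \ref{c:hyp} is the case $R=1$, combined with Lemma \ref{l:eckardt}.\qed

\end{document}
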